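\documentclass[12pt, draftcls, onecolumn]{IEEEtran}
\usepackage{amssymb,amsmath,amsfonts}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{rem}{Remark}[section]
\newcommand{\E}{\mathbb{E}}
\begin{document}

\title{The Capacity Region of the Compound Multiple Access Channel with Conferencing Decoders Is Not Computable}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The two-user discrete memoryless compound multiple access channel with conferencing decoders is considered, with no limit on the number of conferencing rounds. Its capacity region is known for unidirectional cooperation and for physically degraded channels, and has been open in general. It is shown that no algorithm can approximate the sum capacity, given the transition probabilities and the link capacities, to within any fixed number of bits. From a Turing machine, a finite channel and a sum rate are constructed. If the machine halts, the rate is achievable with zero error and one round. Otherwise, it exceeds the sum capacity by an arbitrarily large prescribed amount, even with unlimited interaction over exponentially faster links. Consequently, the region has no single-letter or finite-letter characterization that can be evaluated by an algorithm, and no computable sequence of outer bounds converges to it. The result is then extended to conferencing encoders.
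\end{abstract}

\section{Introduction}

Receivers that are joined by links of their own can discuss their observations before they decode. Conferencing, introduced for encoders in \cite{Willems}, is the standard model for such cooperation. Conferencing decoders were studied for a broadcast message in \cite{Draper}, \cite{Dabora}, and for the compound multiple access channel (MAC), in which both receivers want the messages of two transmitters, in \cite{Simeone}. The latter work gives a single-letter capacity region when one link is absent or the outputs are physically degraded. For the general channel it gives a cut-set outer bound and achievable regions with one and two rounds. Later work includes constant-gap results for Gaussian models \cite{WangTse} and sharper bounds and special cases for broadcast channels \cite{Farsani}, \cite{LeGouic}. The general capacity region has remained unknown.

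Whether every such problem has a single-letter solution is an old question \cite{Korner}. Marton's region was recently shown to be suboptimal for the broadcast channel \cite{Huang}, but this does not exclude another formula. Undecidability is known for network coding and for entropic constraints \cite{Li}, \cite{KuhneYashfe}, \cite{Yashfe}, where the number of nodes or variables grows with the instance and the question is an exact one. Uncomputability is known for channels with memory \cite{Boche}.

This work settles the problem of \cite{Simeone} in the negative. The network has four nodes and no memory, and the obstruction applies to coarse approximation. The contributions are the following:

\begin{itemize}
\item Approximating the sum capacity of the two-user compound MAC with conferencing decoders is shown to be as hard as the halting problem, for any additive tolerance (Sec.~\ref{sec:main});

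\item A converse is developed for conferences with arbitrarily many rounds. It reduces the conference to a sequential prediction rule, and recovers a system of permutations from any code of nearly full rate, linear or not (Sec.~\ref{sec:converse});

\item The result is extended to the model with both conferencing encoders and decoders (Sec.~\ref{sec:cme}).
\end{itemize}

The undecidable problem comes from the refutation of the Aldous--Lyons conjecture \cite{BCLV}, \cite{BCV}, which builds on \cite{MIP}. This is the only deep result that we use without proof. We also borrow two-source extractors \cite{CG}, the density-restoring partition of \cite{GLMWZ}, \cite{GPW}, and the linearity test of \cite{BLR} with its Fourier analysis \cite{BCHKS}. Our accounting of dependence is in the spirit of \cite{Hekstra}. Aligning the codes of separate encoders goes back to \cite{KM}, and disclosing one side of a constraint at a time resembles the product Singleton bound of \cite{Randriam}.

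\section{System Model and Main Definitions}

As in \cite{Simeone}, a compound MAC with conferencing decoders (CM channel) is a memoryless channel $p^*(y_1,y_2|x_1,x_2)$ with finite alphabets, together with two links of capacities $C_{12}$ and $C_{21}$ between the decoders. The model of \cite{Simeone} also has a common message. We set its rate to zero, since a negative result for this section of the region applies to the whole region. Logarithms are in base two, and $[n]=\{1,\dots,n\}$.

\textit{Definition 1}: A code of length $n$ consists of encoders $\mathcal W_j\to\mathcal X_j^n$ ($j=1,2$), a conference of $K$ rounds, and two decoders. In round $k$, decoder $j$ sends a symbol from an alphabet $\mathcal V_{j,k}$, which is a function of $Y_j^n$ and of the symbols received in earlier rounds. The alphabets satisfy
\[
\sum_{k=1}^K\log|\mathcal V_{1,k}|\le nC_{12},\qquad \sum_{k=1}^K\log|\mathcal V_{2,k}|\le nC_{21}.
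\]
After the conference, each decoder estimates the uniformly distributed pair $(W_1,W_2)$. The probability that either estimate is wrong is $P_e$.

\textit{Definition 2}: A pair $(R_1,R_2)$ is \textit{achievable} if there are codes with $|\mathcal W_j|\ge 2^{nR_j}$ and $P_e\to0$ as $n\to\infty$, where $K$ may depend on $n$ in any way. The \textit{sum capacity} $C_{\rm sum}(C_{12},C_{21})$ is the supremum of $R_1+R_2$ over achievable pairs.

\section{Preliminaries}

We first put the undecidable problem in a convenient form.

\textit{Definition 3}: A \textit{wiring problem} consists of a finite set $\Sigma$ of \textit{symbols}, a set $\Lambda\subseteq\Sigma^3$ of \textit{relations}, and a nonempty set $\Theta$ of \textit{types}, each of which is a map $\Sigma\to\{\mathrm{fix},\mathrm{swap},\mathrm{free}\}$. A \textit{model} of length $n$ consists of types $\theta_1,\dots,\theta_n$ and, for each $g\in\Sigma$, a permutation $\sigma_g$ of the $m=2n$ \textit{points} $\omega=(i,d)\in[n]\times\{0,1\}$. Write $\bar\omega=(i,1-d)$. The point $\omega$ is \textit{bad} if one of the following holds:
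\begin{itemize}
\item $\sigma_g\sigma_h\omega\ne\sigma_k\omega$ for some $(g,h,k)\in\Lambda$;
\item for some $g$, either $\theta_i(g)=\mathrm{fix}$ and $\sigma_g\omega\neq\omega$, or $\theta_i(g)=\mathrm{swap}$ and $\sigma_g\omega\ne\bar\omega$.
\end{itemize}

\begin{prop}\label{p:wiring}
From a Turing machine one can compute a wiring problem and a rational $\beta>0$ with the following property. If the machine halts, some model has no bad point. Otherwise, every model has at least $\beta m$ bad points.
\end{prop}

\begin{proof}
See Appendix \ref{a:wiring}.
\end{proof}

A value of a random variable is called \textit{light} at threshold $k$ if its probability is at most $2^{-k}$, and \textit{heavy} otherwise. There are fewer than $2^k$ heavy values. If an $\ell$-bit variable $A$ lies with probability $q$ in a list of at most $2^k$ values, then
\begin{equation}\label{list}
H(A)\le 1+\ell-q(\ell-k).
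\end{equation}

\begin{prop}\label{p:ext}
Let $\ell_1,\ell_2\ge k\ge2c$ and $2^c\ge8(\ell_1+\ell_2)$ be integers. One can compute a function $G:\{0,1\}^{\ell_1}\times\{0,1\}^{\ell_2}\to\{0,1\}^c$ with the following property. Suppose that $G(A,B)$ is constant, and let $q$ be the probability of the event $\mathcal L$ that both $A$ and $B$ are light at threshold $k$. Then
\begin{equation}\label{ext}
q\,I(A;B|\mathcal L)\ge(c-1)q-2,\qquad I(A;B)\ge(c-1)q-3 .
\end{equation}
\end{prop}

\begin{proof}
We require that every value of $G$ occupy at most a fraction $2^{1-c}$ of every $2^k\times2^k$ rectangle. A random $G$ fails for a given value and rectangle with probability at most $\exp(-2^{2k-c}/3)$, and there are at most $2^{(\ell_1+\ell_2)2^k+c}$ choices. Hence exhaustive search finds such a $G$.

A measure of total mass at most one with atoms at most $2^{-k}$ is dominated by a mixture of uniform distributions on sets of size $2^k$. The product of the marginals of $A$ and $B$ given $\mathcal L$ therefore gives mass at most $2^{1-c}/q^2$ to the support of $(A,B)$. Thus $I(A;B|\mathcal L)\ge c-1-2\log(1/q)$, which gives the first bound. Conditioning on the indicator of $\mathcal L$ changes the mutual information by at most one bit, which gives the second.
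\end{proof}

\section{Uncomputability of the Capacity Region}\label{sec:main}

The next proposition is the main result.

\begin{prop}\label{p:main}
From a Turing machine and an integer $D$, one can compute a finite CM channel with rational transition probabilities, and integers $\Delta\ge D$ and $\rho\le2^\Delta$, such that:
\begin{enumerate}
\item If the machine halts, then $C_{\rm sum}(C_{12},C_{21})\ge\rho$ whenever $C_{12},C_{21}\ge\rho$. This rate is achieved with $P_e=0$ and $K=1$.
\item If the machine does not halt and $C_{12},C_{21}\le2^\Delta$, then no code, of any length and with any number of rounds, has $P_e\le1/2$ and $|\mathcal W_1||\mathcal W_2|\ge2^{n(\rho-\Delta)}$. In particular, $C_{\rm sum}(C_{12},C_{21})\le\rho-\Delta$.
\end{enumerate}
Hence, for no constant $D'$ is there an algorithm that approximates the sum capacity of every CM channel to within $D'$ bits.
\end{prop}

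The last statement follows by taking $D>2D'$ and $C_{12}=C_{21}=\rho$. We describe the channel and prove part 1 here. Part 2 is proved in Sec.~\ref{sec:converse}.

\subsection{The channel}

The inputs determine a \textit{key} $\psi$ in a finite set $\Psi$, a \textit{hint} $\tau\in\{0,1\}^{\rho_\tau}$ that consists of some of the bits of $\psi$, and a \textit{payload} $s=(s_1(x_1),s_2(x_2))\in\{0,1\}^\rho$. The outputs are
\begin{equation}\label{lock}
Y_1=(\tau,Z_1),\qquad Y_2=(\tau,Z_2),
\end{equation}
where the tables $Z_1,Z_2:\Psi\to\{0,1\}^\rho$ are drawn uniformly subject to
\[
Z_1(\psi)\oplus Z_2(\psi)=s .
\]
The tables are far too long to be exchanged. To read a payload, the decoders must therefore find its key, and the hints will suffice for this only if the codes are highly structured. We now define $\psi$, $\tau$ and $s$ from the wiring problem of Proposition \ref{p:wiring}.

\textit{Tracks and shares}: A \textit{track} with two or three \textit{slots} is an array of bit strings, called entries, indexed by the \textit{positions} $p=(\omega,j)$, where $\omega$ is a point and $j$ is a slot. Channel use $i$ carries the entries at the points $(i,0)$ and $(i,1)$. The slots have weights
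\[
(w_0,w_1)=\tfrac1{25}(12,13)\qquad\text{or}\qquad(w_0,w_1,w_2)=\tfrac1{25}(7,8,10).
\]
A set $U$ of positions has weight $w(U)$, and all positions together have weight $m$. One checks that $w(U)=1$ only if $U$ has exactly one position in each slot. Cut an $\ell$-bit string into consecutive blocks of lengths $w_0\ell,w_1\ell,\dots$. Its \textit{share} at a position in slot $j$ is block $j$.

\textit{Encoder 1}: All tracks of encoder 1 have $N$-bit entries, and $a^u_p$ denotes the entry of track $u$ at $p$. Each symbol has three \textit{core} tracks with two slots. Each relation has three core tracks and three \textit{link} tracks, all with three slots. The links of $(g,h,k)$ are \textit{attached}, respectively, to $h$ by slots $(0,1)$, to $g$ by slots $(1,2)$, and to $k$ by slots $(0,2)$. The attached slots are identified, in this order, with slots $0$ and $1$ of the symbol. Let $F$ be the number of tracks of encoder 1.

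An input $x_1$ consists of a type $\theta$ and the entries for one channel use, subject to one restriction. In the first core of each symbol $g$, the entry at $(\omega,0)$ must equal the entry at $(\omega,1)$ if $\theta(g)=\mathrm{fix}$, and the entry at $(\bar\omega,1)$ if $\theta(g)=\mathrm{swap}$. Two positions forced to agree in this way are \textit{twins}.

\textit{Books and groups}: The \textit{book} of a relation consists of its cores and links. The book of a symbol consists of its cores and of the links attached to it, read on their attached slots. Within each book, the three cores are joined pairwise by \textit{edges}, and each link is joined to the first core. Two tracks are joined by at most one edge. A \textit{group} is either a book or a single track. Number the groups $\gamma=1,\dots,\Gamma$. Let $\Omega_\gamma$ be the set of positions of group $\gamma$, and let $A^\gamma_p$ be the tuple of the entries of its tracks at $p$.

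\textit{Encoder 2}: For each group $\gamma$, encoder 2 has one track $b^\gamma$ on $\Omega_\gamma$, with unrestricted $N_\gamma$-bit entries.

\textit{Payload}: The string $s_j$ consists of the shares of all entries of encoder $j$ in the channel use. The one exception is that a link contributes the shares of a two-slot track on its attached slots, and nothing on its other slot. We write $w_u$ for the weights by which track $u$ contributes. The lengths of $s_1$ and $s_2$ are $\rho_1=2FN$ and $\rho_2=2\sum_\gamma N_\gamma$, and $\rho=\rho_1+\rho_2$.

\textit{Key and hint}: The key is the list of the following strings, over all positions $p$ of the channel use:
\begin{itemize}
\item a \textit{group check} $G_\gamma(A^\gamma_p,b^\gamma_p)$ of $c_\gamma$ bits, for each group $\gamma$;
\item an \textit{edge check} $G_e(a^u_p,a^{u'}_p)$ of $c_e$ bits, for each edge $e=\{u,u'\}$ of each book.
\end{itemize}
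The hint consists of the shares of all checks. Thus $n\rho_\tau=m(\sum_\gamma c_\gamma+\sum_ec_e)$.

\textit{Parameters}: Let $\eta\le1/4$ be a power of $1/2$, to be fixed in Sec.~\ref{sec:converse}, and put
\begin{equation}\label{par}
\begin{gathered}
\epsilon=\eta^6,\qquad N_\gamma=\epsilon^{-\gamma}N,\qquad c_\gamma=\epsilon^{\gamma+1}N,\qquad \Delta=\epsilon c_\Gamma/2,\\
c_e=\eta^3N\ \text{ in the book of a relation},\qquad c_e=\eta^4N\ \text{ in the book of a symbol}.
\end{gathered}
\end{equation}
The functions $G_\gamma$ and $G_e$ are those of Proposition \ref{p:ext}, with thresholds $\epsilon N$ and $\eta N$, respectively. Choose $N$ so large that these functions exist, all lengths in (\ref{par}) are multiples of $25$, $\Delta\ge\max\{D,13\}$, and $\rho+\rho_\tau\le2^\Delta$. This is possible because all lengths are linear in $N$.

\subsection{Achievability}

Suppose that the machine halts, and take a model of length $n$ with no bad point. Partition the positions of each symbol $g$ into the \textit{classes} $\{(\omega,0),(\sigma_g\omega,1)\}$. Partition those of each relation $(g,h,k)$ into the classes $\{(\omega,0),(\sigma_h\omega,1),(\sigma_k\omega,2)\}$. Since $\sigma_g\sigma_h=\sigma_k$, the classes of a relation restrict, on the attached slots of each link, to the classes of the corresponding symbol.

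Encoder 1 sends the types of the model. Both encoders make every track constant on each of its classes, and use these constants as their message bits. Twins lie in one class, so the inputs are admissible. The rates are $R_1=\rho_1$ and $R_2=\rho_2$.

Every check is constant on each class, and the shares on a class make up the whole string. The hints therefore give all keys to both decoders. They exchange $Z_1(\psi)$ and $Z_2(\psi)$ in one round, at $\rho$ bits per channel use in each direction, and obtain all payloads. The shares in the payloads make up every class constant. Repeating this zero-error code proves part 1 of Proposition \ref{p:main}.

\subsection{Discussion}

\begin{rem}
A single-letter or $k$-letter region is normally a union of polytopes whose bounds are sums of mutual informations, over auxiliary variables of bounded cardinality. If $k$ and the cardinality bounds are computable from the channel, the maximal sum rate of such a region can be found to any precision by a grid search. By Proposition \ref{p:main}, no such region is the capacity region of every CM channel, or is within a constant number of bits of it.
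\end{rem}

\begin{rem}
No algorithm can enumerate valid upper bounds whose infimum is always $C_{\rm sum}$. Otherwise, one could run the machine while waiting for a bound below $\rho$, and thereby decide whether it halts. Thus no computable hierarchy of converse arguments is complete for this channel.
\end{rem}

\begin{rem}
Part 1 uses one round and part 2 allows any number. The conclusion therefore also holds for the capacity with at most $K$ rounds, for every $K\ge1$. In contrast, the region is single-letter as soon as one of the two links is removed \cite{Simeone}.
\end{rem}

\section{Converse for Any Number of Rounds}\label{sec:converse}

Suppose that a code violates part 2 of Proposition \ref{p:main}. We will construct a model with few bad points. Deleting the worst message of either user does not increase $P_e$, so we may assume that
\[
2^{n(\rho-\Delta)}\le|\mathcal W_1||\mathcal W_2|\le2^{n\rho}.
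\]
Throughout, $O(x)$ denotes a quantity bounded by $x$ times a fixed polynomial in $\Gamma$. The polynomial does not depend on the machine, the code, $n$, $N$ or $\eta$.

\subsection{From conferencing to prediction}

The first step removes the tables and the conference.

\begin{prop}\label{p:lock}
Let $\lambda=\log(C_{12}+C_{21}+\rho+\rho_\tau)+11$. There is a set $\mathcal A$ of at least $2^{-n\lambda}|\mathcal W_1||\mathcal W_2|$ message pairs, and for each of them an ordering $i_1,\dots,i_n$ of the channel uses, such that on $\mathcal A$:
\begin{enumerate}
\item the index $i_t$ and the key $\psi_{i_t}$ are functions of $\tau^n$ and $s_{i_1},\dots,s_{i_{t-1}}$;
\item the message pair is a function of $\tau^n$ and $s_{i_1},\dots,s_{i_n}$.
\end{enumerate}
\end{prop}

\begin{proof}
See Appendix \ref{a:lock}.
\end{proof}

Our parameters give $\lambda\le2\Delta=\epsilon c_\Gamma$. From now on, $(W_1,W_2)$ is uniform on $\mathcal A$, and its value is called the \textit{outcome}. We index points and positions by the time $t$ instead of $i_t$. Positions are ordered by time, then by slot, then by point.

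We will consider sequences of \textit{disclosures}, that is, functions of the outcome that are revealed one after another. A step that reveals nothing discloses a blank. The \textit{past} of a step consists of all earlier disclosures, and ``light'' and ``heavy'' refer to the conditional distribution given the past. Each sequence starts with $\tau^n$ and discloses the payload of time $t$ last among the disclosures of time $t$. Hence $i_t$ and all checks of time $t$ are determined by the past when that time begins, so that (\ref{ext}) applies to them.

\subsection{Fresh positions}

For a group $\gamma$, consider the following sequence. Disclose $\tau^n$ and the complete tracks $b^{\gamma'}$, $\gamma'<\gamma$, in their original indexing. Then, at each time, disclose the tuples $A^\gamma_p$ in order, followed by $s_1$ and $s_2$. Call $p$ \textit{fresh} if $A^\gamma_p$ is light, at threshold $\epsilon N$, just before it is disclosed. Let $P_\gamma$ be the set of fresh positions.

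\begin{prop}\label{p:fresh}
For every group, $\E|P_\gamma|\le m+O(\epsilon m)$.
\end{prop}

\begin{proof}
See Appendix \ref{a:fresh}.
\end{proof}

At a position that is not fresh, $A^\gamma_p$ lies in a list of at most $2^{\epsilon N}$ values. The list is determined by $W_2$, $\tau^n$, the earlier payloads, and the earlier tuples of the same group. So each track of encoder 1 is generated from about $mN$ bits of its own, which is the size of its payload. This will allow us to treat these tracks as nearly independent, although they belong to one encoder.

\subsection{Recovering the permutations}

A \textit{run} is specified by an \textit{active} book, an ordered edge $(u,u')$ of that book, and a fixed subset $S$ of its positions. It first discloses $(W_2,\tau^n)$. At each time it then passes through the books of the relations, and then through the books of the symbols. The latter are skipped if the active book belongs to a relation. In book $\gamma$, it does the following at each position $p$ of that time, in order.
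\begin{enumerate}
\item It discloses whether $p\in P_\gamma$.
\item If $p\in P_\gamma$, it discloses some of the entries at $p$, one at a time. In an inactive book these are the entries of the first two cores. In the active book they are all entries except that of $u'$ if $p\in S$, and all except that of $u$ if $p\notin S$.
\item If $p\notin P_\gamma$ and the book is active, it discloses in one step which of $a^u_p$ and $a^{u'}_p$ are heavy at threshold $\eta N$. It then discloses the heavy ones, and we say that these tracks are \textit{listed} at $p$. If neither is heavy, it discloses $a^u_p$, and $p$ is called \textit{extra}.
\end{enumerate}
At the end of each time it discloses the payload of each track of encoder 1.

Let $U_{uu'}(S)$ and $V_{uu'}(S)$ be the sets of positions at which the entries of $u$ and of $u'$, respectively, are disclosed. Together they cover all positions of the active book.

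\begin{prop}\label{p:runs}
(a) In every run, the expected number of extra positions is $O(\eta m)$.

(b) Fix a track $u$ of encoder 1, and take up to three runs whose active edges contain $u$. Let $U$ be the set of positions at which $u$ is disclosed in at least one of them, and $L$ the set at which it is listed in at least one. Let $\overline U$ be $U$ together with all twins of its elements in track $u$. For each outcome, let $\zeta_u\ge0$ be the maximum of
\[
w_u(\overline U)-|U\setminus L|
\]
over all such choices of runs, including the empty choice. Then $\E\zeta_u=O(\eta m)$.
\end{prop}

\begin{proof}
See Appendix \ref{a:runs}.
\end{proof}

These are counting statements about sets of positions. The last step shows that they force the class structure used in the achievability proof.

\begin{prop}\label{p:model}
The wiring problem has a model of length $n$ with $O(\eta m)$ bad points.
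\end{prop}

\begin{proof}
See Appendix \ref{a:model}.
\end{proof}

Choose $\eta$ so that the bound in Proposition \ref{p:model} is smaller than $\beta m$. This choice is computable from $\beta$ and $\Gamma$. By Proposition \ref{p:wiring}, the machine then halts. This proves part 2 of Proposition \ref{p:main}.

\section{Conferencing Encoders and Decoders}\label{sec:cme}

The second model of \cite{Simeone} also lets the encoders confer before transmission, over links of capacities $\bar C_{12}$ and $\bar C_{21}$, as in \cite{Willems}.

\begin{prop}
Fix $\bar C_{12}$ and $\bar C_{21}$. No algorithm approximates the sum capacity of the compound MAC with conferencing encoders and decoders to within any fixed number of bits.
\end{prop}

\begin{proof}
Use the channel of Proposition \ref{p:main}, and put $\bar C=\bar C_{12}+\bar C_{21}$. Part 1 is unaffected. Suppose that the machine does not halt, and take a code with $P_e\le1/4$. The transcripts of the encoders partition $\mathcal W_1\times\mathcal W_2$ into at most $2^{n\bar C}$ rectangles. Those with conditional error probability at most $1/2$ contain at least half of the pairs. Each of them defines a CM code, so part 2 gives $|\mathcal W_1||\mathcal W_2|\le2^{n(\rho-\Delta+\bar C)+1}$. The sum capacity is thus at most $\rho-\Delta+\bar C$, and $\Delta$ can be made arbitrarily large.
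\end{proof}

\section{Conclusions}

We have shown that the capacity region of the two-user compound MAC with conferencing decoders cannot be computed, even approximately and even when interaction is unlimited. The single-letter results for unidirectional cooperation and degraded channels thus have no general counterpart. The reason is that the cheapest way for the decoders to make use of their observations can depend on a combinatorial structure shared by the two codebooks, and the existence of that structure is undecidable.

The alphabets and link capacities in our construction grow with the machine, and the gap $\Delta$ is small relative to $\rho$. The result therefore does not address fixed alphabets, approximation within a constant factor, or the Gaussian model. The proof also uses both transmitters, so the single-transmitter problem of \cite{Draper} is not settled here.

\appendices

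\section{Proof of Proposition \ref{p:wiring}}\label{a:wiring}

A \textit{subgroup test} is a probability distribution on finitely many challenges. A challenge is a finite set of words in a finitely generated free group, together with a family of accepted subsets of it. In an action of the free group on a finite set, an element passes a challenge if the set of its words that fix the element is accepted. The value of the action is the probability that a uniform element passes a random challenge.

We use the following result of \cite[Secs.~6 and 7]{BCLV}, whose main ingredient (Theorem 7.4 there) is proved in \cite{BCV}. \textit{From a Turing machine one can compute a subgroup test and a rational $\beta_0>0$ such that some finite action has value $1$ if the machine halts, and every finite action has value at most $1-\beta_0$ otherwise.}

Let $\mathcal K$ contain the words of all challenges. Let $\mathcal D$ be the family of subsets of $\mathcal K$ that pass every challenge of positive probability. If $\mathcal D$ is empty, the machine does not halt. We then output one symbol $g$, the relation $(g,g,g)$ and the single type ``swap'', with $\beta=1/2$.

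Otherwise, take a symbol $[v]$ for the empty word $1$, for each generator and its inverse, and for each suffix $v$ of a word in $\mathcal K$. Impose $([a],[v],[av])$ for each such suffix $av$ with first letter $a$, and $([a],[a^{-1}],[1])$ for each generator $a$. For $v\in\mathcal K$ and $j=1,2$, add symbols $f_{vj},f'_{vj},f''_{vj}$ and the relations
\[
(f_{vj},[v],f''_{vj}),\qquad([v],f'_{vj},f''_{vj}).
\]
A type is obtained as follows. Choose $B\in\mathcal D$, and assign ``fix'' to $[1]$ and to every $[v]$ with $v\in B$. Assign ``fix'' or ``swap'' to each $f_{vj}$ and $f'_{vj}$, so that for every $v\notin B$ the two assignments differ for some $j$. All other symbols are free.

Given an action of value $1$ on $[n]$, let $\sigma_{[v]}(i,d)=(vi,d)$. Properly color the nontrivial cycles of $v$ by pairs of bits $(\kappa_{v1},\kappa_{v2})$, and color its fixed points arbitrarily. Let $f_{vj}$ add $\kappa_{vj}(i)$ to $d$, let $f'_{vj}$ add $\kappa_{vj}(vi)$ to $d$, and define $f''_{vj}$ by the relations. This model has no bad point.

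Conversely, take a model with $b$ bad points, and let each generator $a$ act by $\sigma_{[a]}$. By induction on the length $|v|$, the action of $v$ differs from $\sigma_{[v]}$ on at most $(2|v|+1)b$ points. Let $\omega$ be a point that is not bad, and let $B$ come from its type. If $v\in B$, then $\sigma_{[v]}\omega=\omega$. If $v\notin B$ and $\sigma_{[v]}\omega=\omega$, the relations give $\sigma_{f_{vj}}\omega=\sigma_{[v]}\sigma_{f'_{vj}}\omega$. Then $f_{vj}$ fixes $\omega$ exactly when $f'_{vj}$ does, for both $j$, contrary to the type. So all but $Qb$ points pass every challenge, where $Q=1+\sum_{v\in\mathcal K}(2|v|+1)$. Take $\beta=\beta_0/Q$.

\section{Proof of Proposition \ref{p:lock}}\label{a:lock}

Regard $Z_j^n$ as an array with a $\rho$-bit value in each \textit{cell} $(i,\psi)\in[n]\times\Psi$. Let $\mathbb P_0$ be the law under which the two arrays are independent and uniform. Given the messages, the true law is $\mathbb P_0$ conditioned on an event of probability $2^{-n\rho}$. With $M=|\mathcal W_1||\mathcal W_2|$, it follows that
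\begin{equation}\label{null}
\frac12\le\frac{2^{n\rho}}M\sum_{\tau^n}\mathbb P_0[\mathcal E(\tau^n)].
\end{equation}
Here $\mathcal E(\tau^n)$ is the event that, when the conference is carried out with hints $\tau^n$, decoder 1 outputs a pair $\hat w$ whose hints are $\tau^n$ and whose keys and payloads satisfy $Z_{1,i}(\psi_i)\oplus Z_{2,i}(\psi_i)=s_i$ for all $i$.

Fix $\tau^n$ and work under $\mathbb P_0$. Send the conferencing symbols one at a time, drop those with a one-element alphabet, and append $\hat w$ as a last symbol. The symbols carry at most $\ell=n(C_{12}+C_{21}+\rho)$ bits, and there are at most $\ell$ of them.

\textit{Opening cells}: We follow the conference while revealing further information. At every moment, the arrays consistent with what has been revealed form a product $\mathcal B_1\times\mathcal B_2$. Call $\mathcal B_j$ \textit{dense} if, on every set $I$ of cells where $Z_j^n$ has not been revealed, each value has probability at most $2^{-(\rho-4)|I|}$.

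To \textit{split} $\mathcal B_j$, start with the remainder $\mathcal B'=\mathcal B_j$. Choose a maximal set $I$ of unrevealed cells, possibly empty, on which some value has probability at least $2^{-(\rho-4)|I|}$ in $\mathcal B'$. Remove the arrays with that value as one part, and repeat until nothing remains. Then reveal which part contains $Z_j^n$; this reveals $Z_j^n$ on the corresponding $I$. By maximality, each part is dense. This is the partition of \cite{GPW}.

After each symbol, split the set of its sender. If $I\ne\emptyset$, reveal the other array on $I$, call these cells \textit{open}, and split the other set. Continue alternately until a split returns $I=\emptyset$. Both sets are then dense. At the very end, open those cells $(i,\psi_i(\hat w))$ that are not yet open, revealing first $Z_1^n$ and then $Z_2^n$ on them. Whenever a set $I$ is opened, the second array is revealed from a dense set. Hence, given everything revealed before that step,
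\begin{equation}\label{dense}
\text{each value of $Z_1^n\oplus Z_2^n$ on any $I'\subseteq I$ has probability at most $2^{-(\rho-4)|I'|}$.}
\end{equation}

\textit{Few cells are opened}: Let $J$ be the number of cells opened before the very end. Let $\delta\ge0$ be the sum over $j$ of $\rho$ times the number of unrevealed cells of $Z_j^n$, minus $\log|\mathcal B_j|$. Write $\delta'$ for its increase in one step. There are three kinds of step.
\begin{itemize}
\item For a symbol from $\mathcal V$, we have $\E2^{\delta'}\le|\mathcal V|$.
\item For the revelation of the other array, we have $\E2^{\delta'}\le1$.
\item For a split, $\delta'\le\log(1/q)-4|I|$, where $q=|\mathcal B'|/|\mathcal B_j|$ when the part is removed. Since $\E q^{-1/2}\le\int_0^1x^{-1/2}dx=2$, we have $\E2^{\delta'/2+2|I|}\le2$.
\end{itemize}
There are at most $J+\ell$ splits. Multiplying the conditional bounds, with Jensen's inequality for the first two kinds, gives $\E\,2^{\delta/2+2J-(J+\ell)-\ell/2}\le1$. So $\E2^J\le2^{3\ell/2}$. With $J_0=2\ell+n(\rho+\rho_\tau+2)$, the event $J>J_0$ contributes at most $1/4$ to the right side of (\ref{null}).

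\textit{Prediction}: A \textit{rule} is a decision tree that repeatedly names a new index $i$ and a key, and then sees a payload $s_i$. A payload sequence is \textit{matched} by the rule if it belongs to a message pair with hints $\tau^n$ whose keys are those named by the rule. Let $M(\tau^n)$ be the largest number of sequences matched by one rule.

Number the cells in their order of opening. Fix a set of $n$ numbers not exceeding $J_0+n$, and call the cells with these numbers \textit{marked}. Let $\mathcal E'$ be the event that $\mathcal E(\tau^n)$ holds and the marked cells are exactly the cells $(i,\psi_i(\hat w))$. We claim that
\begin{equation}\label{marked}
\mathbb P_0[\mathcal E']\le2^{-(\rho-4)n}M(\tau^n).
\end{equation}
Suppose that $r$ marked cells have been opened so far, with distinct indices; otherwise $\mathcal E'$ has already failed. They give a list of $r$ indices, keys and payloads, the payloads being the values of $Z_1^n\oplus Z_2^n$. Let $\Phi$ be the largest number of matched completions that a rule can obtain by continuing from this list.

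We show by backward induction that the conditional probability of $\mathcal E'$ is at most $2^{-(\rho-4)(n-r)}\Phi$. This is clear at the end, and it is preserved by steps that open no marked cell. If a step opens a set $I'$ of marked cells, apply (\ref{dense}). The sum of the new values of $\Phi$, over the possible payloads on $I'$, is at most the old value, because a rule may name the cells of $I'$ next. This proves (\ref{marked}).

Put $B=C_{12}+C_{21}+\rho+\rho_\tau$. Since $J_0+n\le6Bn$, there are at most $(17B)^n$ markings. Thus (\ref{null}) and (\ref{marked}) give
\[
\sum_{\tau^n}M(\tau^n)\ge\frac M4\,(16\cdot17B)^{-n}\ge2^{-n\lambda}M .
\]
For each $\tau^n$, choose an optimal rule and one message pair for each matched sequence. These pairs form $\mathcal A$.

\section{Proof of Proposition \ref{p:fresh}}\label{a:fresh}

The size of $\mathcal A$ gives $I(W_1;W_2)\le n\lambda$. Call a disclosure one-sided if it is a function of the past and of one message. A one-sided disclosure $v$ from $W_1$ lowers $I(W_1;W_2|\text{past})$ by $I(v;W_2|\text{past})\ge0$, and similarly for $W_2$. Any other disclosure raises it by at most its length.

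Reorder the initial disclosures so that the tracks $b^{\gamma'}$, $\gamma'<\gamma$, come first. They are one-sided. Given them, so are the hints of the group checks $\gamma'<\gamma$ and of all edge checks. The remaining hints have $m\sum_{\gamma'\ge\gamma}c_{\gamma'}\le mc_\gamma(1+2\epsilon)$ bits. All later disclosures are one-sided. Hence
\[
\sum_pI(A^\gamma_p;b^\gamma_p|\text{past})\le n\lambda+mc_\gamma(1+2\epsilon).
\]
By (\ref{ext}) and $1\le\lambda\le\epsilon c_\gamma$, the expected number of positions at which both $A^\gamma_p$ and $b^\gamma_p$ are light is at most $m+O(\epsilon m)$.

It remains to show that $b^\gamma_p$ is rarely heavy. The disclosures determine the outcome, so their conditional entropies add up to $\log|\mathcal A|\ge n(\rho-\Delta-\lambda)$. The hints, the tuples $A^\gamma_p$ and the tracks $b^{\gamma'}$ with $\gamma'<\gamma$ have total length $O(\epsilon N_\gamma m)$, by (\ref{par}). Therefore the conditional entropies of the payload shares of $b^\gamma$ fall short of their lengths by $O(\epsilon N_\gamma m)$ in total. Each share has at least $N_\gamma/4$ bits, and it lies in a list of at most $2^{\epsilon N}$ values whenever $b^\gamma_p$ is heavy. By (\ref{list}), the expected number of such positions is $O(\epsilon m)$.

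\section{Proof of Proposition \ref{p:runs}}\label{a:runs}

For fixed $W_1$, the outcome is determined by $s_2^n$ and the hints of the group checks. Comparing this with the size of $\mathcal A$ gives $\log|\mathcal W_2|\le n\rho_2+m\sum_\gamma c_\gamma+n\lambda$. Hence
\begin{equation}\label{total}
H(W_1|W_2,\tau^n)\ \ge\ \log|\mathcal A|-\log|\mathcal W_2|-n\rho_\tau\ \ge\ FNm-m\sum_ec_e-O(\epsilon Nm).
\end{equation}

\textit{The dependence budget}: Consider a run. After the initial step, each disclosure $v$ is either a flag or belongs to one track, as an entry or a payload. The flags have $O(m)$ bits in total. The conditional entropies of all these disclosures add up to $H(W_1|W_2,\tau^n)$.

Fix a track $u$. Form a second sequence by additionally disclosing, at the start of each time, all entries of $u$ for that time. Apply Proposition \ref{p:fresh} to the group $\{u\}$. An entry of $u$ can be described by one flag, followed by $N$ bits if its position is fresh and $\epsilon N$ bits otherwise. So the added disclosures have total conditional entropy at most $Nm+O(\epsilon Nm)$. In the second sequence, the original disclosures of $u$ have zero conditional entropy. Both sequences have the same total, so
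\begin{equation}\label{track}
\sum_{v\text{ of }u}H(v|\text{past})+\sum_{v\text{ not of }u}I(v;a^u_{\le t}|\text{past})\le Nm+O(\epsilon Nm).
\end{equation}
Here $a^u_{\le t}$ denotes the entries of $u$ up to and including the time of $v$. Summing over $u$ and using (\ref{total}) gives
\begin{equation}\label{budget}
\sum_u\ \sum_{v\text{ not of }u}I(v;a^u_{\le t}|\text{past})\le m\sum_ec_e+O(\epsilon Nm).
\end{equation}

\textit{Entries at fresh positions are light}: Let $\gamma$ be a book that the run visits, and let $r$ be its number of tracks. Enlarge the run by disclosing $A^\gamma_p$, for every $p\in\Omega_\gamma$, right after step 1. The derivation of (\ref{track}) applies to the enlarged sequence. So each track outside the book contributes at most $Nm+O(\epsilon Nm)$ to its total entropy.

All other disclosures of the tracks in the book are now determined by their past. For payloads this is clear. A link also lies in a second book, but it is disclosed there only if that book is active. In that case $\gamma$ belongs to a relation, and its pass comes first.

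By (\ref{total}), the tuples $A^\gamma_p$ therefore have total conditional entropy at least $rNm-O(\eta^3Nm)$. A position outside $P_\gamma$ contributes at most $\epsilon N$, and a position in $P_\gamma$ at most $rN$. With Proposition \ref{p:fresh}, this has two consequences:
\begin{itemize}
\item $\E|P_\gamma|\ge m-O(\eta^3m)$;
\item the entropies of the tuples at fresh positions fall short of $rN$ by $O(\eta^3Nm)$ in total.
\end{itemize}
The shortfall of one entry, given the other entries of the tuple, is at most that of the tuple. It is no larger when we condition only on the past of the original run, at any moment of step 2 before this entry is disclosed. By (\ref{list}), for each track and each such moment, the expected number of fresh positions at which its entry is heavy is $O(\eta^3m)$.

\textit{Proof of (a)}: Let $e$ be an edge of a visited book. At each fresh position, step 2 discloses at least one end of $e$. Apply (\ref{ext}) when the first end is disclosed. These disclosures contribute at least
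\[
(c_e-1)\big(m-O(\eta^3m)\big)-O(m)\ \ge\ mc_e-O(\eta^6Nm)
\]
to the left side of (\ref{budget}). Different edges contribute different terms. By the first bound in (\ref{ext}), the extra positions contribute further terms. Their sum is at least $c_e-1$ times the expected number of extra positions, less $O(m)$, where $e$ is now the active edge.

If the active book belongs to a symbol, all books are visited. Then (\ref{budget}) leaves $O(\eta^6Nm)$ for the extra positions, and $c_e=\eta^4N$. If it belongs to a relation, the skipped edges leave $O(\eta^4Nm)$, and $c_e=\eta^3N$. In both cases (a) follows.

\textit{Proof of (b)}: We give a prefix-free description of the outcome, using for each outcome the runs that attain $\zeta_u$. First write $W_2$ and $\tau^n$. With $O(m)$ more bits, write the specification and all flags of these runs, the types, and the sets $P_{\{u'\}}$ of all tracks $u'$. Then, for each time in turn, write the following.
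\begin{enumerate}
\item The entries of every track $u'\ne u$, with $N$ bits at a fresh position of $\{u'\}$ and an $\epsilon N$-bit list index elsewhere.
\item The entries of $u$ on $U$, in order, with an $\eta N$-bit list index on $L$ and $N$ bits on $U\setminus L$.
\item The payload shares of $u$ at the positions outside $\overline U$.
\end{enumerate}
Each list in item 2 can be computed when it is needed. Indeed, the past of the relevant run consists of data already written and of entries of $u$ at earlier positions of $U$. The three items give the payload, and hence the next channel use. So the description determines the outcome. Its length is at most
\[
\log|\mathcal W_2|+n\rho_\tau+N\sum_{u'\ne u}|P_{\{u'\}}|+N(m-\zeta_u)+O(\eta Nm).
\]
The expected length is at least $\log|\mathcal A|$. Now (\ref{total}) and Proposition \ref{p:fresh} give $\E\zeta_u=O(\eta m)$.

\section{Proof of Proposition \ref{p:model}}\label{a:model}

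For each outcome, let $\xi$ be the sum of all $\zeta_u$ and, over all ordered edges, of the number of extra positions averaged over a uniformly random $S$. By Proposition \ref{p:runs}, $\E\xi=O(\eta m)$. For an edge between two cores of a book $\gamma$, the sets $U_{uu'}(S)$ and $V_{uu'}(S)$ cover $\Omega_\gamma$. This gives $m\le|P_\gamma|+\xi$. Together with Proposition \ref{p:fresh}, it yields $\E\big||P_\gamma|-m\big|=O(\eta m)$.

Fix an outcome for which $\xi$ and all $\big||P_\gamma|-m\big|$ are $O(\eta m)$. From now on, expectations refer only to random sets of positions, each of which is uniformly distributed. We write $x\lesssim y$ for $x\le y+O(\eta m)$. We write $A\approx B$ if the expected size of the symmetric difference $A\triangle B$ is $O(\eta m)$. In the weights $w$ of a book, every position has weight between $1/4$ and $1$.

Fix a book, with positions $\Omega$ and fresh set $P$, and number its cores $1,2,3$. Apart from extra positions, the unlisted part of $U_{uu'}(S)$ is $P\cap S$, and that of $V_{uu'}(S)$ is $P\setminus S$. Call these their \textit{bases}. Proposition \ref{p:runs}(b) gives the following rule for up to three such sets of the same track $u$:
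\begin{equation}\label{rule}
\E\,w_u(\text{union of the sets})\lesssim\E\,|\text{union of their bases}| .
\end{equation}

\textit{Step 1: Complements.} For an edge between cores, $U_{uu'}(S)$ and $V_{uu'}(S)$ cover $\Omega$, and by (\ref{rule}) each has expected weight $\lesssim m/2$. So each has expected weight $m/2\pm O(\eta m)$, and $V_{uu'}(S)\approx U_{uu'}(S)^c$. Again by (\ref{rule}), two such sets of the same core with the same base are approximately equal. Put $T(S)=U_{12}(S)$. Going around the triangle gives
\[
T(S)\approx V_{12}(S)^c\approx U_{23}(S^c)^c\approx V_{23}(S^c)\approx U_{31}(S)\approx V_{31}(S)^c\approx T(S^c)^c .
\]
This is where three cores are needed.

\textit{Step 2: Each position follows one position of $S$.} Let $\chi_p(S)$ be $-1$ if $p\in T(S)$ and $1$ otherwise. Let $\hat\chi_p(I)$, $I\subseteq\Omega$, be its Fourier coefficients with respect to the characters $(-1)^{|I\cap S|}$, and put $\mu_p=\hat\chi_p(\emptyset)$. By Step 1, $\sum_pw(p)|\mu_p|=O(\eta m)$.

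Let $S,S'$ be independent, and put $S''=S\triangle S'$. The probability that $p$ lies in none of $T(S),T(S'),T(S'')$ is
\[
\frac18\Big(1+3\mu_p+3\mu_p^2+\sum_I\hat\chi_p(I)^3\Big).
\]
The union of the three bases has expected size $3|P|/4$. So (\ref{rule}) gives $\sum_pw(p)\sum_I\hat\chi_p(I)^3\ge m-O(\eta m)$. Let $I_p$ maximize $\hat\chi_p(I)$. By Parseval's identity, $\sum_I\hat\chi_p(I)^3\le\hat\chi_p(I_p)$. Hence
\[
T(S)\approx\{p:\ |I_p\cap S|\text{ is odd}\},
\]
and $I_p=\emptyset$ for only $O(\eta m)$ positions.

Next, obtain $S'$ from $S$ by changing the membership of each position independently with probability $1/4$. The union of the two bases has expected size $5|P|/8$. At least one of $|I_p\cap S|$ and $|I_p\cap S'|$ is odd with probability $1/2+(1-2^{-|I_p|})/4$, if $I_p\neq\emptyset$. This is $5/8$ if $|I_p|=1$, and at least $11/16$ if $|I_p|\ge2$. By (\ref{rule}), $|I_p|=1$ for all but $O(\eta m)$ positions. So there is a map $\pi:\Omega\to\Omega$ with
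\begin{equation}\label{pi}
T(S)\approx\pi^{-1}(S).
\end{equation}

\textit{Step 3: Classes.} For any fixed $S_0\subseteq\Omega$, apply (\ref{rule}) and (\ref{pi}) to $S$ and $S\triangle S_0$, whose union is $S\cup S_0$. This gives
\[
\tfrac12\big(m+w(\pi^{-1}(S_0))\big)\lesssim\tfrac12\big(|P|+|P\cap S_0|\big),
\]
so $w(\pi^{-1}(S_0))\lesssim|P\cap S_0|$. Take $S_0=\{v:w(\pi^{-1}(v))>1_P(v)\}$. Since the fibers of $\pi$ have total weight $m$, we obtain
\[
\sum_v\big|w(\pi^{-1}(v))-1_P(v)\big|=O(\eta m).
\]
All weights are multiples of $1/25$. Hence all but $O(\eta m)$ positions lie in fibers of weight exactly $1$, and these fibers have one position in each slot. The remaining positions are equally divided among the slots, so we can regroup them arbitrarily in the same form. This partitions $\Omega$ into $m$ \textit{classes}. In the book of a symbol $g$, define $\sigma_g$ by writing the classes as $\{(\omega,0),(\sigma_g\omega,1)\}$. Take the types of the model from the outcome.

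\textit{Step 4: Types.} In the book of a symbol, Proposition \ref{p:runs}(b) and (\ref{pi}) show that $\pi^{-1}(S)$, together with its twins in the first core, has expected weight $\lesssim m/2$. A position belongs to this set with probability $3/4$ if it has a twin in another fiber, and with probability $1/2$ otherwise. So all but $O(\eta m)$ pairs of twins are classes. This means that the ``fix'' and ``swap'' conditions fail at $O(\eta m)$ points.

\textit{Step 5: Relations.} Let $u$ be a link, in either of its books. The set $V_{u1}(S)$ of core 1 has the same base as $T(S^c)$. By (\ref{rule}), it is contained in $T(S^c)\approx\pi^{-1}(S^c)$, up to $O(\eta m)$ positions on average. Since $U_{u1}(S)$ contains the complement of $V_{u1}(S)$,
\begin{equation}\label{link}
\E\,|\pi^{-1}(S)\setminus U_{u1}(S)|=O(\eta m).
\end{equation}

Let $u$ belong to the relation $r$ and be attached to the symbol $g$. Use the indices $r$ and $g$ for objects of the two books, and regard $\Omega_g$ as a subset of $\Omega_r$. Take independent uniform sets $S\subseteq\Omega_r$ and $S'\subseteq\Omega_g$, and put
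\[
R=\pi_r^{-1}(S),\qquad S''=S'\triangle(R\cap\Omega_g).
\]
Then $S''$ is also uniform. Apply Proposition \ref{p:runs}(b) to the three sets $U^r_{u1}(S)$, $U^g_{u1}(S')$ and $U^g_{u1}(S'')$.

A position of $U\setminus L$ is extra in one of the runs, or lies in $P_r\cap S$, or lies in $P_g\cap(S'\cup S'')$ but not in $U^r_{u1}(S)$. By (\ref{link}), apart from $O(\eta m)$ positions on average, it thus lies in $P_r\cap S$ or in $(P_g\cap S')\setminus R$. Hence
\[
\E|U\setminus L|\lesssim|P_r|/2+|P_g|/4\lesssim3m/4 .
\]
On the other hand, by (\ref{link}), $U$ contains $R\cup\pi_g^{-1}(S'\cup R)$, up to $O(\eta m)$ positions on average. A position $p\in\Omega_g$ lies in this set with probability $3/4$ if $\pi_r(p)=\pi_r(\pi_g(p))$, and with probability $7/8$ otherwise. The weights $w_u$ are those of $\Omega_g$, with total $m$. So $\pi_r(p)=\pi_r(\pi_g(p))$ for all but $O(\eta m)$ positions. It follows that all but $O(\eta m)$ classes of $g$ are contained in classes of $r$.

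Apply this to the three links of $r=(g,h,k)$. All but $O(\eta m)$ classes $\{(\omega,0),(\omega',1),(\omega'',2)\}$ of $r$ satisfy
\[
\omega'=\sigma_h\omega,\qquad\omega''=\sigma_g\omega',\qquad\omega''=\sigma_k\omega .
\]
So $\sigma_g\sigma_h\omega=\sigma_k\omega$ for all but $O(\eta m)$ points. Summing over all relations and symbols completes the proof.

\begin{thebibliography}{99}

\bibitem{Willems} F. M. J. Willems, ``The discrete memoryless multiple access channel with partially cooperating encoders,'' \textit{IEEE Trans. Inform. Theory}, vol. 29, no. 3, 1983.

\bibitem{Draper} S. C. Draper, B. J. Frey and F. R. Kschischang, ``Interactive decoding of a broadcast message,'' in \textit{Proc. 41st Allerton Conference}, 2003.

\bibitem{Dabora} R. Dabora and S. Servetto, ``Broadcast channels with cooperating decoders,'' \textit{IEEE Trans. Inform. Theory}, vol. 52, no. 12, 2006.

\bibitem{Simeone} O. Simeone, D. G\"und\"uz, H. V. Poor, A. Goldsmith and S. Shamai (Shitz), ``Compound multiple access channels with partial cooperation,'' arXiv:0807.4548, 2008.

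\bibitem{WangTse} I.-H. Wang and D. Tse, ``Interference mitigation through limited receiver cooperation,'' \textit{IEEE Trans. Inform. Theory}, vol. 57, no. 5, 2011.

\bibitem{Farsani} R. K. Farsani and W. Yu, ``Capacity bounds for broadcast channels with bidirectional conferencing decoders,'' \textit{IEEE Trans. Inform. Theory}, vol. 69, 2023.

\bibitem{LeGouic} N. Le Gouic, Y. Steinberg and M. Wigger, ``On the optimality of decode and forward for some cooperative broadcast channels,'' arXiv:2601.08592, 2026.

\bibitem{Korner} J. K\"orner, ``The concept of single-letterization in information theory,'' in \textit{Open Problems in Communication and Computation}, Springer, 1987.

\bibitem{Huang} M. Huang, Y. Liu and Y. Liu, ``Sub-optimality of Marton's inner bound for the two-receiver broadcast channel,'' arXiv:2608.19869, 2026.

\bibitem{Li} C. T. Li, ``Undecidability of network coding, conditional information inequalities, and conditional independence implication,'' arXiv:2205.11461, 2022.

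\bibitem{KuhneYashfe} L. K\"uhne and G. Yashfe, ``On entropic and almost multilinear representability of matroids,'' arXiv:2206.03465, 2022.

\bibitem{Yashfe} G. Yashfe, ``On the recognition problem for limits of entropy functions,'' arXiv:2509.06302, 2025.

\bibitem{Boche} H. Boche, R. F. Schaefer and H. V. Poor, ``Shannon meets Turing: Algorithmic computability of the capacities of finite-state channels,'' \textit{Commun. Inf. Syst.}, vol. 20, 2020.

\bibitem{BCLV} L. Bowen, M. Chapman, A. Lubotzky and T. Vidick, ``The Aldous--Lyons conjecture I: Subgroup tests,'' arXiv:2408.00110, 2024.

\bibitem{BCV} L. Bowen, M. Chapman and T. Vidick, ``The Aldous--Lyons conjecture II: Undecidability,'' arXiv:2501.00173, 2025.

\bibitem{MIP} Z. Ji, A. Natarajan, T. Vidick, J. Wright and H. Yuen, ``MIP$^*$=RE,'' arXiv:2001.04383, 2020.

\bibitem{CG} B. Chor and O. Goldreich, ``Unbiased bits from sources of weak randomness and probabilistic communication complexity,'' \textit{SIAM J. Comput.}, vol. 17, no. 2, 1988.

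\bibitem{GLMWZ} M. G\"o\"os, S. Lovett, R. Meka, T. Watson and D. Zuckerman, ``Rectangles are nonnegative juntas,'' \textit{SIAM J. Comput.}, vol. 45, no. 5, 2016.

\bibitem{GPW} M. G\"o\"os, T. Pitassi and T. Watson, ``Query-to-communication lifting for BPP,'' \textit{SIAM J. Comput.}, vol. 49, no. 4, 2020.

\bibitem{BLR} M. Blum, M. Luby and R. Rubinfeld, ``Self-testing/correcting with applications to numerical problems,'' \textit{J. Comput. Syst. Sci.}, vol. 47, no. 3, 1993.

\bibitem{BCHKS} M. Bellare, D. Coppersmith, J. H\aa stad, M. Kiwi and M. Sudan, ``Linearity testing in characteristic two,'' \textit{IEEE Trans. Inform. Theory}, vol. 42, no. 6, 1996.

\bibitem{Hekstra} A. P. Hekstra and F. M. J. Willems, ``Dependence balance bounds for single-output two-way channels,'' \textit{IEEE Trans. Inform. Theory}, vol. 35, no. 1, 1989.

\bibitem{KM} J. K\"orner and K. Marton, ``How to encode the modulo-two sum of binary sources,'' \textit{IEEE Trans. Inform. Theory}, vol. 25, no. 2, 1979.

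\bibitem{Randriam} H. Randriambololona, ``An upper bound of Singleton type for componentwise products of linear codes,'' \textit{IEEE Trans. Inform. Theory}, vol. 59, no. 12, 2013.

\end{thebibliography}
\end{document}
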